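\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gs}{\mathfrak{s}}
\newcommand{\on}{\operatorname}
\newcommand{\GFuk}{\on{Fuk}^{\#}}
\newcommand{\Symp}{\on{Symp}^{\#}}
\newcommand{\Cat}{\on{Cat}}
\newcommand{\Fun}{\on{Func}}
\newcommand{\Hom}{\on{Hom}}
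\newcommand{\ind}{\on{ind}}
\newcommand{\id}{\on{id}}
\newcommand{\pt}{\on{pt}}
\newcommand{\ainfty}{{$A_\infty$\ }}

\begin{document}

\title{A chain-level $2$-category for Lagrangian correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Compact monotone symplectic manifolds are shown to form a symmetric monoidal $(\infty,2)$-category with duals and adjoints, whose morphism categories are the extended Fukaya categories of Lagrangian correspondences. The extended Fukaya category is a $2$-functor on it. Its composition law agrees with embedded geometric composition of balanced correspondences. The construction does not use strip shrinking.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Weinstein \cite{wein} proposed that the morphisms from a symplectic manifold $M_0$ to another one $M_1$ should be the \emph{Lagrangian correspondences}, that is, the Lagrangian submanifolds of $M_0^-\times M_1$. In the monotone case Wehrheim and Woodward \cite{ww:func} organized these into a $2$-category. Its $1$-morphisms are sequences of correspondences and its $2$-morphisms are quilted Floer cohomology classes. Ma'u, Wehrheim and Woodward \cite{mww} lifted part of that structure to Floer cochains. They defined extended Fukaya categories $\GFuk(M_0,M_1)$ and $\GFuk(M)=\GFuk(\pt,M)$, and an \ainfty functor
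\begin{equation}\label{mwwfunctor}
\Phi:\GFuk(M_0,M_1)\to\Fun(\GFuk(M_0),\GFuk(M_1)).
\end{equation}
They also compared $\Phi(L_{12})\circ\Phi(L_{01})$ with the functor of an embedded geometric composition. In \cite[Section 1.1]{mww} they left open the construction of the whole $2$-category at chain level, which they call the \emph{Weinstein--Fukaya} $2$-category, and of a categorification $2$-functor on it.

This paper supplies both, and adds a symmetric monoidal structure with duals and adjoints. Two later lines of work come closest. Fukaya \cite{fuk} treats all compact symplectic manifolds and immersed unobstructed correspondences. He obtains composition bifunctors, a homotopy for their associativity, and a homotopy for their compatibility with \eqref{mwwfunctor}, but not the higher coherences. Bottman's $2$-associahedra \cite{bot} led to definitions of $(A_\infty,2)$-categories \cite{bc,bw} and to a program for constructing a symplectic one \cite{ab,bw}. As far as we know, that program has not been completed, even in the monotone case. It has to deal with colliding seams, and with boundary strata that are fiber products. Neither occurs in the construction given here.

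\subsection{Summary of results}

The objects are \emph{backgrounds}: compact symplectic manifolds with a fixed monotonicity constant $\tau\geq0$, a background class for orientations, and a value for the disk invariant. A \emph{brane} is a monotone Lagrangian correspondence with the usual extra structure; see Section \ref{branesec}. Minimal Maslov number two is allowed, with any disk invariant. The coefficient ring $\Bbbk$ may be a Novikov field, and then there is no condition on fundamental groups. It may also be $\Z$ or any field if the branes are \emph{balanced}, which is weaker than the torsion condition of \cite{mww}. We write $\Cat_\Bbbk$ for the $\infty$-category of $\Z_2$-graded dg categories over $\Bbbk$ up to quasi-equivalence; see Section \ref{conventions}.

\begin{theorem}\label{main}
{\rm (Weinstein--Fukaya $2$-category)} There is a symmetric monoidal $\infty$-category $\Symp$ enriched in $\Cat_\Bbbk$ with the following properties.
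\begin{enumerate}
\item {\rm (Objects)} Every background is an object, and every object is equivalent to a background. The tensor product is the Cartesian product and the unit is the point.
\item {\rm (Morphisms)} The category $\Hom(M_0,M_1)$ is quasi-equivalent to $\GFuk(M_0,M_1)$. Sequences of correspondences compose by concatenation, and the diagonal is the identity. On cohomology, the compositions of $2$-morphisms count the quilts of \cite{ww:func}.
\item {\rm (K\"unneth)} The tensor product functors
$$\Hom(M_0,M_1)\otimes\Hom(N_0,N_1)\to\Hom(M_0\times N_0,M_1\times N_1)$$
are fully faithful.
\item {\rm (Duals and adjoints)} Every background has a dual, obtained by reversing the symplectic form. Every $1$-morphism has a left and a right adjoint. For a brane these are shifts of its transpose.
\item {\rm (Independence)} Up to symmetric monoidal equivalence, $\Symp$ does not depend on the perturbation data.
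\end{enumerate}
\end{theorem}

By (d), every background is fully dualizable in the sense of \cite{lurie:tft}. Adjoints on the level of cohomology are discussed by Wehrheim \cite{wehr}, and individual K\"unneth functors are constructed in \cite{amorim,fuk}.

\begin{theorem}\label{categorify}
{\rm (Categorification $2$-functor)} There is an enriched functor $\Symp\to\Cat_\Bbbk$ that sends $M$ to $\GFuk(M)$. On morphism categories it gives a functor \eqref{mwwfunctor} that induces on cohomology the functor of \cite{ww:func}. Moreover, there are dg categories $\FF(M_0,M_1)$, quasi-equivalent to $\GFuk(M_0,M_1)$ and with the same objects, on which concatenation extends to strictly associative dg functors
$$\FF(M_0,M_1)\otimes\FF(M_1,M_2)\to\FF(M_0,M_2).$$
In this model $\Phi(L_{12})\circ\Phi(L_{01})$ is equal to the functor of the sequence $(L_{01},L_{12})$.
\end{theorem}

\begin{theorem}\label{geomcomp}
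{\rm (Geometric composition)} Let $L_{01}:M_0\to M_1$ and $L_{12}:M_1\to M_2$ be balanced branes. Suppose that $L_{01}\times_{M_1}L_{12}$ is transverse and connected, and embeds in $M_0^-\times M_2$ with balanced image $L_{02}$. Then $L_{02}$ has an orientation, parity and relative spin structure for which the following holds. If the disk invariants satisfy $w(L_{02})=w(L_{01})+w(L_{12})$, for instance if all three minimal Maslov numbers exceed two, then $L_{02}$ is equivalent in $\Symp$ to the composite of $L_{01}$ and $L_{12}$. In particular $\Phi(L_{12})\circ\Phi(L_{01})\simeq\Phi(L_{02})$.
\end{theorem}

The proofs rest on the following observation. If an identity $1$-morphism is never the target of a nontrivial $2$-morphism, then every patch of every quilt that one needs is a disk. The space of quilts of a given combinatorial type is then contractible, so Floer cochains form a homotopy algebra over a \emph{discrete} operad $\PP$ of combinatorial types. To obtain the tensor product as well, we let any number of patches meet along a seam, and call the resulting domains \emph{foams}.

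\begin{theorem}\label{strict}
{\rm (Strict action of foams)} The Floer cochain complexes form an algebra over the Boardman--Vogt resolution of $\PP$. As such they are quasi-isomorphic to a strict algebra over $\PP$.
\end{theorem}

Identity $1$-morphisms are restored at the end, by inverting a morphism from the empty sequence to the diagonal.

Several ingredients are borrowed. Section \ref{modulisec} follows the theory of family quilt invariants in \cite{mww}. The resolution and rectification are those of Boardman--Vogt \cite{bv} and May \cite{may}, and Abouzaid--Groman--Varolgunes \cite{agv} use a similar rectification in Hamiltonian Floer theory. Tamarkin \cite{tam} describes a weak dg $2$-category by a contractible operad, and Joyal--Kock \cite{jk} study strict associativity with weak units. Localization as a way of defining Fukaya categories is due to Abouzaid and Seidel; see \cite{gps}. Branched quilts have also been proposed in connection with group actions \cite{chm}. The free ends in Section \ref{composesec} are modelled on the Y-end of Lekili--Lipyanskiy \cite{ll}.

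The statement one would most like is Theorem \ref{main} for all compact symplectic manifolds, with Fukaya's categories of immersed unobstructed Lagrangians as morphism categories. That is not proved here; our method would need virtual counts of foams. Three comparisons are also left out. We do not relate $\Symp$ to the $(A_\infty,2)$-categories of \cite{bc,bw}. We identify our functor \eqref{mwwfunctor} with that of \cite{mww} only on cohomology. Finally, we construct orientations and $\Z_2$-gradings directly and do not compare them with \cite{ww:orient}, so agreement with \cite{ww:func,mww} means that the same moduli spaces are counted.

\section{Graphs and the operad of foam types}

\subsection{Backgrounds and branes}\label{branesec}

Fix $\tau\geq0$, and let $R$ be $\Z$ or a field. For an oriented real vector bundle $E$, let $\gs(E)$ be the $\Z_2$-gerbe whose trivializations are the stable spin structures on $E$. Its class is $w_2(E)$. It is additive in $E$, and a frame of $E$ trivializes it. Twice any $\Z_2$-gerbe is canonically trivial. If $2=0$ in $R$, all gerbes and spin structures are to be omitted.

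\begin{definition} {\rm (Backgrounds)}
A \emph{background} is a closed connected symplectic manifold $(M,\omega)$ with $\omega=\tau c_1$ on $\pi_2(M)$, together with a $\Z_2$-gerbe $\gb_M$ and an element $w_M\in R$. Its \emph{dual} $M^\vee$ is $(M,-\omega)$ with the gerbe $\gb_M+\gs(TM)$ and the element $-w_M$. We identify $M^{\vee\vee}$ with $M$. A \emph{word} is a finite, possibly empty, sequence $A$ of backgrounds. The product $|A|$ of its letters is a background, with the sum $\gb_A$ of their gerbes and the sum $w_A$ of their elements.
\end{definition}

\begin{definition} {\rm (Branes)}
A \emph{brane} $L:A\to B$ is a closed oriented Lagrangian submanifold of $X=|A|^-\times|B|$, with a \emph{parity} in $\Z_2$ used to shift degrees, such that the following hold.
\begin{enumerate}
\item {\rm (Monotonicity)} $2\omega=\tau\mu$ on $\pi_2(X,L)$, where $\mu$ is the Maslov index.
\item {\rm (Relative spin structure)} A trivialization of $\gs(TL)+\gs(T|A|)+\gb_A+\gb_B$ over $L$ is given.
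\item {\rm (Disk invariant)} $w(L)=w_B-w_A$.
\end{enumerate}
Here $w(L)$ is the signed number of holomorphic disks of Maslov index two through a generic point of $L$. On each component of $L$ it is independent of the choices; see \cite{oh} and \cite[Section 4.4]{mww}. The letters of $A$ and $B$ are the \emph{input ports} and \emph{output ports} of $L$.
\end{definition}

The term $\gs(T|A|)$ is absent from \cite{mww}. It absorbs the shift of background class in their composition theorem. Since $L$ is oriented, every nonconstant holomorphic disk has $\mu\geq2$.

\begin{definition} {\rm (Coefficients)} We work in one of two settings.
\begin{enumerate}
\item {\rm (Novikov case)} $R$ is a field, and $\Bbbk$ is the field of series $\sum a_iq^{\lambda_i}$ with $a_i\in R$ and real $\lambda_i\to\infty$.
\item {\rm (Balanced case)} $\tau>0$, $\Bbbk=R$ and $q=1$. Each background carries a unitary connection on $\det_\C TM$ with Chern form $\omega/\tau$. Over a brane, $\det_\C TX$ has a canonical unit section, in which the connection is a closed one-form. Each brane is required to be \emph{balanced}, meaning that this form is exact.
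\end{enumerate}
\end{definition}

The balanced condition is the Bohr--Sommerfeld monotonicity of \cite{ww:floer}. By monotonicity, the one-form vanishes on loops that are contractible in $X$. So if $[\omega]=\tau c_1$ and the image of $\pi_1(L)$ in $\pi_1(X)$ is torsion, as in \cite{mww}, then $L$ is balanced for any choice of connections.

\subsection{Graphs}

\begin{definition} {\rm (Diagrams and graphs)}
A \emph{diagram} $D:A\to B$ consists of vertices $v=1,\dots,n$ with $n\geq 0$, words $A_v,B_v$, and a label-preserving bijection from the letters of $A$ and all $B_v$ to the letters of $B$ and all $A_v$. The pairs of the bijection are the \emph{edges}. We require that there is no directed cycle. Substitution of diagrams for vertices makes the diagrams into a colored operad $\OO$, whose colors are pairs of words. A \emph{graph} is a diagram with a brane $L_v:A_v\to B_v$ at each vertex.
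\end{definition}

An edge is \emph{internal} if it joins two vertices, \emph{free} if it meets no vertex, and a \emph{leg} otherwise. A graph is \emph{proper} if it has at least one vertex and no free edge. Substituting graphs $G_i$ into a diagram $D$ gives a graph $D(G_1,\dots,G_n)$. Special cases are the series composite $G\cdot G'$, in which $G$ comes first, the parallel composite $G\otimes G'$, and the graph $\id_A$ without vertices. A \emph{chain} is a nonempty series composite of branes between one-letter words. Chains are the generalized Lagrangian correspondences of \cite{ww:func}.

For graphs $G,H:A\to B$ write $G\preceq H$ if every free edge of $H$ is a free edge of $G$, and if in addition $G=H$ when $H$ has no vertices. This relation is transitive and is preserved by substitution. It always holds when $H$ is proper.

\subsection{Foam types}

\begin{definition} {\rm (Closed graphs)}
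A \emph{closed graph} $\Gamma$ has a finite set $V^s$ of \emph{source vertices} and a finite nonempty set $V^t$ of \emph{target vertices}, each labelled by a brane. A port is \emph{initial} if it is an output port of a source vertex or an input port of a target vertex, and \emph{final} otherwise. The \emph{edges} of $\Gamma$ are the pairs of a label-preserving bijection from the initial ports to the final ones. Some of the edges are declared to be \emph{marked}.
\end{definition}

Suppose that $G\preceq H$ and that $H$ has vertices. Delete the free edges of $H$ from both graphs, reverse $H$, and join the two along $A$ and $B$. This gives a closed graph $\Gamma(G,H)$, whose source vertices come from $G$ and whose target vertices come from $H$. We mark the internal edges of $H$. The unmarked edges then correspond to those edges of $G$ that are not free edges of $H$.

\begin{definition} {\rm (Types)}
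A \emph{type} $F$ with inputs $\Gamma_1,\dots,\Gamma_k$, $k\geq0$, and output $\Gamma_0$ is a label-preserving bijection
$$V^t(\Gamma_0)\sqcup\bigsqcup_{i\geq1}V^s(\Gamma_i)\longrightarrow V^s(\Gamma_0)\sqcup\bigsqcup_{i\geq1}V^t(\Gamma_i).$$
Its pairs are the \emph{seams}, directed from the first vertex to the second. A \emph{side} is a seam together with a port of its brane. A \emph{corner} is an edge of one of $\Gamma_0,\dots,\Gamma_k$. Each port of each vertex lies on one side and one corner, so the sides and corners form disjoint cycles. These cycles are the \emph{patches}, and each is labelled by a background. A \emph{root} is a corner that is a marked edge of an input or an unmarked edge of the output.
\end{definition}

\begin{definition} {\rm (Progressive types)}
Give the time $-\infty$ to the source vertices and unmarked edges of the output, and the time $+\infty$ to its target vertices and marked edges. A type is \emph{progressive} if each input can be given a real time, shared by its vertices and edges, so that
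\begin{enumerate}
\item the time strictly decreases along every seam, and
\item every patch has exactly one root, which is strictly earlier than its other corners.
\end{enumerate}
\end{definition}

If the output of $F'$ is the $i$-th input of $F$, the composite $F\circ_iF'$ is defined by following seams through $\Gamma_i$. The identity bijection gives a progressive type $1_\Gamma$ from $\Gamma$ to $\Gamma$.

\begin{lemma}\label{operad}
{\rm (The operad of types)} Progressive types form a colored operad $\PP$. Each patch of a composite is obtained by joining patches of the factors along corners in the pattern of a tree. No nontrivial permutation of the inputs fixes a progressive type.
\end{lemma}

\begin{proof}
Choose times for $F$ and $F'$, and let $\theta$ be the time of the $i$-th input of $F$. Rescale the times of $F'$, including $\pm\infty$, into $[\theta-\epsilon,\theta+\epsilon]$. Give the vertices and edges of $\Gamma_i$ the times $\theta\pm\epsilon$ that they now have in $F'$. For small $\epsilon$ the strict inequalities for $F$ persist. So time decreases along every string of seams. In particular no string closes up, and (a) holds for the composite.

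Each edge of $\Gamma_i$ is a corner of one patch of $F$ and one patch of $F'$, and it is the root of exactly one of the two. Draw an arrow from that patch to the other one. At most one arrow leaves each patch, and the time of the root strictly decreases along arrows. Hence each connected component is a tree, with exactly one patch whose root is not an edge of $\Gamma_i$. That root is earlier than all other corners in the component. Polygons joined along a tree form a single polygon, so the components are the patches of the composite, and (b) holds. The operad axioms are clear from the description by bijections.

Suppose that a nontrivial permutation fixes $F$, and let $i$ be a latest input that it moves. Some seam ends at a target vertex of $\Gamma_i$. It starts at the output or at a later input, so the permutation fixes its starting vertex. It must then fix the other end of the seam, a contradiction.
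\end{proof}

\begin{lemma}\label{pasting}
{\rm (Pasting types)} The following types are progressive. In each, the seams join corresponding copies of a vertex, and inputs without vertices are omitted.
\begin{enumerate}
\item {\rm (Isomorphism)} For an isomorphism $G\to G'$ of graphs with vertices, the type with no input and output $\Gamma(G,G')$.
\item {\rm (Vertical composition)} For $G\preceq H\preceq K$, the type with inputs $\Gamma(G,H)$, $\Gamma(H,K)$ and output $\Gamma(G,K)$.
\item {\rm (Substitution)} For a diagram $D$ and $G_i\preceq H_i$, the type with inputs $\Gamma(G_i,H_i)$ and output $\Gamma(D(G_\bullet),D(H_\bullet))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give the inputs in (b) the times $1$ and $2$, and those in (c) the time $0$. The condition on seams is immediate, and we list the patches.

In (a), each leg gives a monogon whose corner is a root. Each internal edge gives a bigon with one unmarked and one marked output corner.

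In (b), each internal edge of $G$, $H$ or $K$ gives a bigon. Its root has time $-\infty$, $1$ or $2$ respectively, and its other corner has time $1$, $2$ or $+\infty$. Each other edge of $G$ that is not free in $K$ gives one patch, whose root is its only output corner. This patch is a triangle for a leg, a quadrilateral for a free edge that is not free in $H$, and a bigon for an edge that is free in $H$.

In (c), an internal edge of $G_i$ or $H_i$ gives a bigon as in the identity type. Let $e$ be any other edge of $D(G_\bullet)$ that is not free in $D(H_\bullet)$. It is a string of edges of $D$, linked by free edges of the $G_i$. In $D(H_\bullet)$ it falls into pieces, since it is broken at those links that are not free in $H_i$. One patch runs along the whole string. Its input corners are these breaks and the legs of the $G_i$ at the ends of $e$. Its output corners are the pieces that are internal in $D(H_\bullet)$, which are marked, and $e$ itself, which is its only root. These patches account for all corners.
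\end{proof}

\section{Moduli spaces of pseudoholomorphic foams in families}\label{modulisec}

\subsection{Floer data and foams}

Let $\Gamma$ be a closed graph. Give each edge $e$ a width $\delta_e\in\{\frac12,1\}$, and identify it with $[0,\delta_e]$, starting at its initial port. A tuple of maps $u_e:I\times[0,\delta_e]\to M_e$ has the \emph{folding}
$$\hat u(s,t)=\bigl(u_e(s,t),u_e(s,\delta_e-t)\bigr)_e\in X_\Gamma:=\prod_eM_e\times M_e^-,\qquad 0\leq t\leq\tfrac15.$$
The factors of $X_\Gamma$ correspond to the ports. The boundary condition is $\hat u(s,0)\in\prod_vL_v$.

\begin{definition} {\rm (Floer data)}
A \emph{Floer datum} for $\Gamma$ consists of widths, of Hamiltonians $h_e$ on $[0,\delta_e]\times M_e$ that vanish near the endpoints, and of compatible almost complex structures. The latter are structures $J_{e,t}$ on $M_e$ for $\frac15\leq t\leq\delta_e-\frac15$, and $J_t$ on $X_\Gamma$ for $0\leq t\leq\frac15$. Near $t=\frac15$ the family $J_t$ is split and smoothly continues $\bigoplus_e J_{e,t}\oplus-J_{e,\delta_e-t}$. Near $t=0$ it is a product over the vertices. We say that $J$ is \emph{coupled} in the region $t\leq\frac15$, and there Floer's equation is imposed on $\hat u$.
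\end{definition}

Cut each edge into pieces of width $\frac14$ and fold. Floer's equation on $\R\times\Gamma$ then becomes the equation for a single strip in a product manifold, with products of branes and diagonals as boundary conditions. Its stationary solutions are the \emph{generators}. The datum is \emph{regular} if
\begin{itemize}
\item the generators are nondegenerate and all trajectories are regular;
\item no holomorphic sphere of Chern number one passes through a generator;
\item the disks of Maslov index two through a generator, with boundary on some $L_v$, are cut out transversally.
\end{itemize}

Regular data exist with all widths equal to $1$ and with $h_e$ supported in $0<t<\frac15$. Indeed, generic $h_e$ make the generators nondegenerate, and the last two conditions hold for generic $J$ as in \cite{oh}. Folding at $t=\frac12$ turns a trajectory into a strip in $X_\Gamma$, and $J_t$ can be varied arbitrarily on $X_\Gamma$ for $t$ in an open interval. This suffices for transversality, because the regular points of a nonconstant strip are dense \cite{fhs,oh}. Coupling is allowed only for the sake of this argument. From now on the colors of $\PP$ are closed graphs with regular Floer data.

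\begin{definition} {\rm (Foams)} A \emph{foam} of type $F\in\PP$ consists of the following data.
\begin{enumerate}
\item {\rm (Patches)} For each patch $p$, a Riemann surface $S_p$. It is a closed disk with a boundary puncture for each corner and a boundary arc for each side.
\item {\rm (Ends)} Disjoint holomorphic strip-like ends at the corners, of the form $(-\infty,1]\times[0,\delta_e]$ for inputs and $[-1,\infty)\times[0,\delta_e]$ for the output.
\item {\rm (Seams)} For each side, a germ of collar $\R\times[0,\epsilon)\to S_p$. It is holomorphic for an output port and antiholomorphic for an input port. On the ends its first coordinate is $s+c$ at a source vertex and $-s+c$ at a target vertex. The constant $c$ depends only on the vertex.
\item {\rm (Perturbation data)} One-forms $\kappa_p\in\Omega^1(S_p,C^\infty(M_p))$ that vanish near the boundary, and a domain-dependent compatible almost complex structure $J$. They equal the Floer data for $s\leq0$ on the inputs and for $s\geq0$ on the output. The structure $J$ may be coupled, as in a Floer datum, on finitely many disjoint embedded pieces $I\times\Gamma$, with $I$ an interval. These pieces include the ends.
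\end{enumerate}
\end{definition}

Given maps $u_p:S_p\to M_p$, the collars of a seam labelled $L:A\to B$ combine them into one map $\R\times[0,\epsilon)\to|A|^-\times|B|$. We call this the \emph{folded chart}. A \emph{solution} is a tuple $u$ of finite energy that satisfies $(du-Y_\kappa)^{0,1}=0$ and has boundary values in $L$ in each folded chart. Here $Y_\kappa$ is the Hamiltonian vector field of $\kappa$. For the pasting types of chains these are pseudoholomorphic quilts \cite{ww:quilts}.

The output of one foam can be glued to an input of another, with a neck of any length. By Lemma \ref{operad} the glued patches are disks, so the result is a foam of the composite type.

\begin{lemma}\label{extend}
{\rm (Extension of families)} Let $P$ be a closed ball of dimension $\geq0$. Every smooth family of foams of type $F$ over a neighborhood of $\partial P$ extends over $P$, after shrinking the neighborhood.
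\end{lemma}

\begin{proof}
A coupled $J$ has a canonical path to a split one: interpolate linearly between its metric and the block diagonal part, and take the associated compatible structures. Using this path over a collar of $\partial P$, we may assume that $J$ is coupled only on the ends.

The union of the ends and the boundary of a patch has a neighborhood that is glued from half-strips and thin rectangles. This neighborhood is determined by the lengths of the seams between the ends. The lengths are positive numbers, so they extend over $P$, and the neighborhoods can be identified smoothly with a fixed one. The rest of the patch is an open disk. Thus each patch forms a bundle near $\partial P$ whose structure group consists of the compactly supported diffeomorphisms of an open disk. That group is weakly contractible \cite{smale}, so the bundle is trivial and extends. It remains to extend the complex structures of the patches, $J$ and $\kappa$ from the closed subsets on which they are prescribed. All are sections of bundles with contractible fibers.
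\end{proof}

\subsection{Analytic input}

The topological energy $E(u)=\sum_p\int u_p^*\omega+d(\kappa_p(u_p))$ is locally constant and additive under gluing. The $L^2$ energy differs from it by the integral of the curvature of $\kappa$, which vanishes on ends and necks. We use the following standard facts for a compact family of foams, in which necks may be stretched to infinity along boundary faces.

\begin{enumerate}
\item[(A1)] {\rm (Fredholm theory)} Solutions converge exponentially to generators on the ends, and their linearized operators $\DD_u$ are Fredholm. A solution is \emph{regular} if $\DD_u$, together with the derivatives in the parameters, is onto. Near such a solution the moduli space is a manifold of dimension $\ind\DD_u$ plus the number of parameters.
\item[(A2)] {\rm (Compactness)} A sequence of solutions with bounded $E$ has a subsequence that converges to a solution on a possibly broken foam, together with finitely many trajectories, spheres and disks. Energy and index are additive in the limit. A disk contributes $\mu$ to the index and a sphere contributes $2c_1$.
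\item[(A3)] {\rm (Gluing)} A once-broken configuration without bubbles, whose two pieces are regular and rigid, is the limit of exactly one end of the one-dimensional moduli space.
\end{enumerate}

These facts are established for surfaces in \cite[Sections 8--9]{seidel} and \cite{oh}, and for quilts in \cite{ww:quilts,mau} and \cite[Section 3]{mww}. Their proofs use cutoff functions to combine estimates in interior charts, in boundary charts, and on strips. A foam has the same three local models. Near an interior point a solution is a curve in $M_p$ or $X_\Gamma$. Near a seam it is a half-disk in a product manifold with a Lagrangian boundary condition. On an end or neck it is a single strip, as explained above. So the proofs apply to foams without change.

In the balanced case, two maps of the same type and with the same limits satisfy
\begin{equation}\label{energyindex}
E(u)-E(u')=\tfrac\tau2\,(\ind\DD_u-\ind\DD_{u'}).
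\end{equation}
To see this, trivialize the tangent bundles over the patches, in the same way on the ends for both maps. Stokes' theorem expresses the area divided by $\tau$ as a boundary integral of the connection form. Along a seam, this integral is half the Maslov index plus the integral of an exact form on the brane, and the latter depends only on the limits.

\subsection{Orientations}\label{orientsec}

We recall the orientation of a disk from \cite[Chapter 8]{fooo} and \cite[Section 11]{seidel}. Let $\lambda$ be a loop of oriented Lagrangian subspaces of $\C^N$, based at $\R^N$. Let $d(\lambda)$ be the determinant line of the associated Cauchy--Riemann operator on the disk, tensored with $\det(\R^N)^{-1}$. It has the even degree $\mu(\lambda)$. A spin structure on $\lambda$ orients $d(\lambda)$ as follows. After stabilization, a compatible frame of $\lambda$ is a loop $g$ in the unitary group. One degenerates the disk to a trivial disk attached to a sphere with clutching function $g$, and uses the complex orientation for the sphere. The resulting orientation has these properties.
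\begin{enumerate}
\item[(O1)] It is continuous, and multiplicative under direct sum and concatenation.
\item[(O2)] It is reversed when the spin structure is changed.
\item[(O3)] Conjugating both the disk and $\C^N$ changes it by $(-1)^{\mu(\lambda)/2}$, since the sphere contributes a complex space of virtual dimension $\deg g=\mu(\lambda)/2$.
\end{enumerate}

Put $n_e=\frac12\dim M_e$. The \emph{reference problem} on $\R\times\Gamma$ has the bundles $\C^{n_e}$ and the boundary condition $\R^{n_e}$ at every port. Its operator is $\partial_s+i\partial_t+\epsilon$ on marked edges and $\partial_s+i\partial_t-\epsilon$ on unmarked edges, for a small $\epsilon>0$. The \emph{reference operator} of a foam is $\overline\partial$ with real boundary conditions, conjugated by a weight so that it has this form on the ends. Equivalently, it is $\overline\partial$ acting on functions that decay exponentially at the root of each patch and may grow slowly at the other corners. If slow growth is allowed at all corners of a disk, then $\overline\partial$ is onto and its kernel consists of the real constants. Requiring decay at one corner removes exactly these constants. So \emph{the reference operator is invertible}.

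For each generator $x$ fix the following \emph{cap data}. Choose a symplectic frame of $TM_e$ and a trivialization of $\gb_{M_e}$ along each $x_e$. Compatible complex structures and zeroth order terms form contractible spaces, so we may treat frames as unitary. At a vertex $v$, conjugate the frames at the input ports. Then $T_xL_v$ becomes an oriented Lagrangian subspace of some $\C^{N}$, and the relative spin structure becomes a spin structure on it. Choose a path of oriented Lagrangian subspaces from $\R^N$ to $T_xL_v$, with a spin structure that extends those at the endpoints. These paths define an operator $\DD_x$ on $\R\times\Gamma$, the \emph{cap}, which is the reference problem at $s=-\infty$ and the linearization at $x$ at $s=+\infty$. Let $o_x$ be the $\Z_2$-graded line $\det\DD_x$, tensored with a fixed odd line for each target vertex of odd parity, and with its inverse for each source vertex of odd parity.

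\begin{proposition}\label{orient}
{\rm (Orientations)} For a map $u$ on a foam, with limits $x_1,\dots,x_k$ at the inputs and $x_0$ at the output, there is an isomorphism of graded lines
$$\det\DD_u\otimes o_{x_1}\otimes\dots\otimes o_{x_k}\cong o_{x_0},$$
canonical up to a positive factor. It is continuous in $u$ and in the foam, and compatible with gluing.
\end{proposition}

\begin{proof}
Extend the frames and the trivializations of the gerbes from the ends over each patch. Glue the caps $\DD_{x_i}$ to the inputs of $\DD_u$, and the reverse of $\DD_{x_0}$ to the output. The resulting operator has the reference form on every end. Along a seam $\sigma$ its boundary condition is a based loop $\lambda_\sigma$ with a spin structure. Bubble these loops off onto disks in the folded charts. This identifies the determinant with that of the reference operator tensored with $\bigotimes_\sigma d(\lambda_\sigma)$. The first factor is trivial. The others are oriented and even, so their order does not matter. The parity lines are paired off by the seams. This gives the isomorphism.

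When foams are glued, the cap at the node cancels against its reverse, the loops are concatenated, and the reference operators glue to a reference operator. So continuity and compatibility with gluing follow from (O1), once we know that the extensions over the patches do not matter.

Two extensions of the trivialization of $\gb_{M_p}$ differ by a class in $H^1(S_p,\text{ends};\Z_2)$. Its values on the sides sum to zero. So it changes an even number of spin structures, and by (O2) it has no effect.

Two extensions of the frame differ by a map $g:S_p\to U(n)$ that equals $1$ on the ends. Let $g_j$, of degree $k_j$, be its restriction to the $j$-th side. Changing the frame inserts a sphere with clutching function $g_j$ near that side. Suppose first that all these spheres are given the complex orientation of the patch. They can be moved together in the interior of $S_p$ through complex linear problems, where they cancel by the null-homotopy $g$. So they have no effect on the orientation. At an output port the complex orientation of the patch is the one we use. At an input port the folded chart is conjugate to the patch, which gives the sign $(-1)^{k_j}$ by (O3). But there the frame also trivializes $\gs(T|A|)$, and $g_j$ changes this trivialization exactly when $k_j$ is odd. By (O2) this gives a second sign $(-1)^{k_j}$, and the two cancel.
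\end{proof}

Let $CF(\Gamma)$ be the direct sum, over the generators $x$, of the free $\Bbbk$-modules of rank one generated by the two orientations of $o_x$ with sum zero. The differential counts rigid trajectories, with weight $q^{E(u)}$ and the signs from Proposition \ref{orient}. The disks in the definition of $w(L)$ are oriented by the same rule: one trivializes the tangent bundles and gerbes over the disk, uses $d(\lambda)$, and divides by the group of dilations and translations of the half-plane.

\begin{lemma} {\rm (Floer complex)} The differential of $CF(\Gamma)$ squares to zero.
\end{lemma}

\begin{proof}
As in \cite{oh} and \cite[Section 4.4]{mww}, the only ends of the moduli spaces of index two trajectories, apart from broken ones, are constant trajectories with a disk of Maslov index two attached at a vertex. Translation of the trajectory is translation of the disk in the folded chart. Its direction is positive at a source vertex and negative at a target vertex. Therefore
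$$\partial^2=\pm q^\tau\Bigl(\sum_{v\in V^s}w(L_v)-\sum_{v\in V^t}w(L_v)\Bigr).$$
The bracket is the sum of the $w_M$ over the initial ports minus the sum over the final ports, and so is zero.
\end{proof}

We write $HF(\Gamma)$ for the cohomology, and $HF(G,H)$ for $HF(\Gamma(G,H))$.

\subsection{Families over cubes}

A \emph{tree} $T$ is a rooted tree with at least one vertex, whose vertices are labelled by composable elements of $\PP$. Vertices with no input or one input are allowed. For an internal edge $e\in\on{Edge}(T)$, let $T/e$ be obtained by composing along $e$, and let $T'_e,T''_e$ be the trees obtained by cutting $e$, with $T'_e$ containing the root.

\begin{definition} {\rm (Consistent systems)}
A \emph{consistent system} assigns to each tree $T$ a smooth family of foams of the composite type, with parameters $r\in[0,1)^{\on{Edge}(T)}$. The assignment is compatible with isomorphisms of trees and satisfies two conditions.
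\begin{enumerate}
\item {\rm (Contraction)} Near $r_e=0$ the family is pulled back from that of $T/e$.
\item {\rm (Gluing)} Near $r_e=1$ it is obtained by gluing the families of $T'_e$ and $T''_e$ with a neck of length $1/(1-r_e)$. A correction to $\kappa$ is allowed, if it is supported away from this neck and vanishes to infinite order at $r_e=1$.
\end{enumerate}
The system is \emph{regular} if all solutions in all its families are regular.
\end{definition}

\begin{proposition}\label{system}
{\rm (Existence of regular systems)} Regular consistent systems exist. A regular consistent system given on a set of trees that is closed under cutting and contraction extends to all trees.
\end{proposition}

\begin{proof}
We use induction on the number of internal edges. By the last claim of Lemma \ref{operad}, applied from the root outwards, a tree has no automorphisms. So it is enough to treat one tree in each isomorphism class.

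The two conditions prescribe the domains and $J$ near each facet of the cube. The prescriptions agree near the corners, by the induction hypothesis and the associativity of gluing. Where several necks are long, the corrections to $\kappa$ inherited from smaller trees are added by inclusion and exclusion. These local choices of $\kappa$ are patched by a partition of unity, as in \cite[Section 9i]{seidel}. Lemma \ref{extend} extends the family over the rest of the cube.

The family is regular on a closed neighborhood of the facets $r_e=0$, since there it is pulled back from regular families by submersions. Over the complement, allow variations of $\kappa$ that are supported away from the ends, seams and long necks, and that decay rapidly at the frontier of this region. Let $\xi$ lie in the cokernel of the universal linearized operator at a solution. The variation of $Y_\kappa$ at a point is arbitrary, so $\xi$ vanishes on an open subset of each patch. The uncoupled part of a patch is connected, so $\xi$ vanishes on it by unique continuation. It then vanishes on the coupled part, by unique continuation for the folding. Thus the universal operator is onto, and the Sard--Smale theorem provides regular data.
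\end{proof}

Given a regular system and an orientation of the cube, the count of rigid solutions defines a map
$$\Phi_T:CF(\Gamma_1)\otimes\dots\otimes CF(\Gamma_k)\to CF(\Gamma_0)$$
of degree $-|\on{Edge}(T)|$.

\begin{proposition}\label{master}
{\rm (Master equation)} The maps $\Phi_T$ are well defined and satisfy
$$[\partial,\Phi_T]=\sum_{e\in\on{Edge}(T)}\pm\bigl(\Phi_{T'_e}\circ_e\Phi_{T''_e}-\Phi_{T/e}\bigr).$$
The signs are given by the boundary orientation of the cube and the Koszul rule.
\end{proposition}

\begin{proof}
Consider a limit as in (A2) of solutions in a moduli space of dimension $d\leq1$. Then $d$ is the sum of the dimensions of the moduli spaces that contain the foam components, the number of broken necks, the indices of the trajectories, and the contributions of the bubbles. By regularity the dimensions are nonnegative and a nonconstant trajectory has positive index. A bubble contributes at least two. So there are no bubbles, and there are at most $d$ breakings. For $d=0$ there are therefore finitely many solutions below any energy, and by \eqref{energyindex} finitely many in all in the balanced case. For $d=1$ the boundary consists of the solutions over the facets $r_e=0$ and, by (A3), of the once-broken configurations. Proposition \ref{orient} orients each moduli space by the orientation of the cube, compatibly with gluing. This gives the signs.
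\end{proof}

\begin{corollary}\label{cohomology}
{\rm (Operations on cohomology)} The groups $HF(\Gamma)$ form an algebra over $\PP$. The operation $\Phi_F$ of a type $F$ may be computed from any regular foam of that type, and $1_\Gamma$ acts as the identity. In particular $HF(\Gamma)$ is canonically independent of the Floer datum.
\end{corollary}

\begin{proof}
Two foams of the same type are joined by a path, by Lemma \ref{extend}. After a generic perturbation this path gives a chain homotopy. Compatibility with composition is Proposition \ref{master} for a tree with one edge. For $1_\Gamma$ use the translation invariant data on $\R\times\Gamma$, whose rigid solutions are the constants.
\end{proof}

\section{The strict model}

\subsection{Rectification}

Let $W$ be the free graded operad over $\Bbbk$ on the trees $T$ with oriented cubes, with the differential given by the right side of the master equation. This is the Boardman--Vogt resolution \cite{bv}, without the relations for units. Proposition \ref{master} says that $CF$ is a $W$-algebra. Let $\PP^+$ be the linearization of $\PP$ with new units adjoined. There is a map $W\to\PP^+$ that sends a tree with one vertex to its label, and all other generators to zero.

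\begin{proof}[Proof of Theorem \ref{strict}]
For $F\in\PP$ let $W_F\subset W$ be the summand with composite $F$. It is the cellular chain complex of the space of trees with composite $F$ and edge lengths in $[0,1]$, where edges of length zero are contracted. Scaling all lengths to zero contracts this space to a point. So $W_F\to\Bbbk$ is a homotopy equivalence.

Denote the free algebra monads by $W$ and $\PP^+$ too. By the last claim of Lemma \ref{operad}, for any collection $X$ of complexes we have
$$(WX)(\Gamma_0)=X(\Gamma_0)\oplus\bigoplus_FW_F\otimes X(\Gamma_1)\otimes\dots\otimes X(\Gamma_k),$$
where $F$ runs over representatives for the permutations of inputs. Hence $WX\to\PP^+X$ is a homotopy equivalence. Now form the two-sided bar constructions \cite[Section 9]{may}
$$CF\longleftarrow B(W,W,CF)\longrightarrow B(\PP^+,W,CF)=:B .$$
They are the total complexes of the simplicial algebras $WW^nCF$ and $\PP^+W^nCF$, and are algebras by means of the shuffle map. Both arrows are maps of $W$-algebras. The left one is a homotopy equivalence, because of the extra degeneracy. The right one is a quasi-isomorphism in each simplicial degree, and hence on total complexes.

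The element $1_\Gamma\in\PP$ acts on $B(\Gamma)$ by an idempotent chain map. It induces the identity on cohomology, by Corollary \ref{cohomology}. Its image $C(\Gamma)$ is therefore quasi-isomorphic to $B(\Gamma)$. Every operation of $\PP$ takes values in $C$. So $C$ is a subalgebra of $B$, and it is a strict unital $\PP$-algebra.
\end{proof}

Since $\Bbbk$ is a principal ideal domain, the complexes $C(\Gamma)$ consist of free modules.

\subsection{Categories of graphs}

Fix one Floer datum for each closed graph. Define a dg category $\CC(A,B)$ whose objects are the graphs $A\to B$. Its complex of morphisms from $G$ to $H$ is
$$\begin{cases}C(\Gamma(G,H))&\text{if $G\preceq H$ and $H$ has vertices,}\\ \Bbbk&\text{if $G=H$ has no vertices,}\\0&\text{otherwise.}\end{cases}$$
Identities and composition are given by the types (a) and (b) of Lemma \ref{pasting}. We write composition in diagrammatic order. Let $D$ be a diagram with a total order on its vertices. The order numbers the vertices of $D(G_\bullet)$, and the types (c) define a dg functor
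\begin{equation}\label{subst}
D:\bigotimes_v\CC(A_v,B_v)\to\CC(A,B).
\end{equation}
For two orders, the renumbering isomorphisms of graphs give a natural isomorphism between the two functors, again through the types (a).

\begin{proposition}\label{Oalg}
{\rm (Coherence)} The $\CC(A,B)$ are dg categories. They form an $\OO$-algebra in the $(2,1)$-category of dg categories.
\end{proposition}

\begin{proof}
We need the category axioms, the functoriality of \eqref{subst}, its compatibility with substitution of ordered diagrams and with permutations, and the naturality, transitivity and substitution rules for the renumbering isomorphisms. Each of these equates two composites of pasting types. A type is only a bijection of vertices, and in each case both composites join the corresponding copies of each vertex. So the two composites are equal in $\PP$, and they act equally on $C$.

We thus have a strict algebra over the operad in groupoids whose objects are diagrams with an order, and in which any two orders on a diagram are uniquely isomorphic. That operad is equivalent to $\OO$.
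\end{proof}

\subsection{Comparison with the extended Fukaya category}

The \ainfty category $\GFuk(M_0,M_1)$ has chains as objects and the complexes $CF(\Gamma(G,H))$ as morphisms. Its map $\mu^d$ counts solutions in a regular family of quilts over the associahedron $K^d$. These quilts have the type of a $d$-fold vertical composition, and the family is given by gluing near the boundary.

Any two choices of data give quasi-equivalent categories, by the argument of \cite[Section 10a]{seidel}. Namely, take two copies of each object, use the two choices on the two copies, and extend them as in Proposition \ref{system}. The two copies of an object are isomorphic by Corollary \ref{cohomology}. For the Lagrangians admitted in \cite{mww} the data may be taken split \cite{ww:const}, and this is the construction given there. We omit the widths that \cite{mww} attach to objects, which do not affect isomorphism classes.

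Let $\FF(M_0,M_1)\subset\CC(M_0,M_1)$ be the full subcategory of chains, with vertices numbered along the chain.

\begin{proposition}\label{compare}
{\rm (Chains)} $\FF(M_0,M_1)$ is quasi-equivalent to $\GFuk(M_0,M_1)$.
\end{proposition}

\begin{proof}
Consider the planar trees with $d$ leaves whose vertices have at least two inputs and are labelled by iterated vertical compositions. Their cubes form the cubical subdivision of $K^d$ \cite{bv}. Sending $\mu^d$ to the sum of the top-dimensional cubes therefore makes every $W$-algebra into an \ainfty category of chains. For the algebra $C$ this category is $\FF(M_0,M_1)$. By Theorem \ref{strict} it is quasi-equivalent to the one obtained from $CF$.

Choose collar coordinates $r_e$ on the associahedra, equal to $1$ on the facet $e$ and compatible with the product decompositions of the facets \cite[Section 4.2]{mww}. Extend them by zero outside the collars. They map $K^d$ onto the union of the cubes, and by (Contraction) our families pull back to a smooth regular family over $K^d$. Where fewer than $d-2$ coordinates are nonzero, this family is locally pulled back from a regular family of smaller dimension, and so has no rigid solutions. The rest of $K^d$ maps diffeomorphically to the top-dimensional cubes. So the \ainfty structure obtained from $CF$ is that of $\GFuk(M_0,M_1)$ for this family.
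\end{proof}

\section{Diagonals, products and transposes}

\subsection{Operations on branes}

One can take the product of two branes. One can merge several input ports, or several output ports, of a brane into a single port labelled by the product. One can turn an input port labelled $M$ into an output port labelled $M^\vee$, or conversely. The \emph{transpose} $L^T:B\to A$ of $L:A\to B$ is the same submanifold as $L$. Its relative spin structure is obtained by adding the canonical trivialization of
$$\gs(T|A|)+\gs(T|B|)=\gs(TL\oplus TL)\quad\text{over }L .$$
These operations may permute the ports, and hence the coordinates of $\R^N$. We then apply the same permutation to the frames of $TL$, and transport the orientation and the spin structure accordingly.

The diagonal $\Delta_M:M\to M$ has a relative spin structure given by the canonical trivializations of $2\gs(TM)$ and $2\gb_M$. Along a loop in $M$ with a frame of $TM$ and a trivialization of $\gb_M$, it induces on $T\Delta_M$ the spin structure of that frame. A diagonal with this property is \emph{standard}; its orientation and parity are arbitrary. The operations above are constant when written in frames. So any diagonal obtained by them from standard diagonals is standard.

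\begin{lemma}\label{branes}
{\rm (New branes)} Standard diagonals are branes, and the operations above take branes to branes. Transposition preserves the orientation of the lines $d(\lambda)$.
\end{lemma}

\begin{proof}
Monotonicity and the balanced condition are immediate. Transposition conjugates a loop $\lambda$ of tangent spaces of $L$, which gives the sign $(-1)^{\mu(\lambda)/2}$ by (O3). It also changes the spin structure of $\lambda$, which is now computed from the frames at the ports $B$ instead of $A$. The change is the difference between two spin structures on $\lambda\otimes\C=\C^N$, namely those of a frame of $\lambda$ and of the standard frame. This difference is $\mu(\lambda)/2$ modulo $2$. By (O2) the two signs cancel.

Conjugation reverses the orientation of the automorphism group of the half-plane, so $w(L^T)=-w(L)$. For a split almost complex structure, a disk of Maslov index two on $L\times L'$ has one constant component, so $w(L\times L')=w(L)+w(L')$. On the diagonal such a disk is a sphere of Chern number one, and these miss a generic point, so $w(\Delta_M)=0$. The other operations change neither the disks nor their signs.
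\end{proof}

\subsection{Types with the same moduli spaces}

\begin{lemma}\label{same}
{\rm (Comparison)} Let $F,F'\in\PP$ be related by one of the following changes. Each alters one input and the output, and all seams mentioned run from that input to the output.
\begin{enumerate}
\item {\rm (Diagonal)} Cut a patch along a new seam, labelled by a standard diagonal, that joins two unmarked corners. The four half-corners are unmarked. Alternatively, add a seam without sides, labelled by the point.
\item {\rm (Product of branes)} Replace two seams by one, labelled by the product.
\item {\rm (Product of backgrounds)} Take a possibly empty set of bigons whose corners are unmarked and run from one given seam to another. Replace them by one bigon, labelled by the product.
\item {\rm (Dual)} Replace one such bigon, labelled $M$, by its conjugate, labelled $M^\vee$.
\item {\rm (Transpose)} Reverse a seam labelled $L:A\to B$, label it by $L^T$ with either parity, and mark the corners at its ports $B$.
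\end{enumerate}
Then there are homogeneous isomorphisms $\iota$ between the Floer cohomologies of corresponding ends, such that
$$\Phi_{F'}(\iota a_1,\dots,\iota a_k)=\pm\iota\Phi_F(a_1,\dots,a_k)$$
for homogeneous $a_i$. Each $\iota$ depends only on the change made at its end, and is the identity on the unaltered inputs. It is even in cases {\rm (b)--(d)}.
\end{lemma}

\begin{proof}
By Corollary \ref{cohomology} we may use any regular data. For the closed graphs of $F$ take Floer data with widths $1$ and with $h_e$ supported in $0<t<\frac15$. They are also regular Floer data for the closed graphs of $F'$. In case (a) the cut is made at $t=\frac12$, and the disks at the new vertex are spheres of Chern number one, which do not occur.

Take a domain of type $F'$ and turn it into one of type $F$. This means erasing the new seam, duplicating or deleting a seam or bigon, conjugating a bigon, or reversing a seam. In case (a) the collars provide the complex structure across the erased seam. Choose generic perturbation data of type $F$ on this domain, with $\kappa$ vanishing near an erased seam. They are regular by the argument for Proposition \ref{system}, and they are also perturbation data of type $F'$. The two problems have the same solutions, energies, kernels and cokernels. In case (a) this holds because a continuous map that solves the equation on both sides of the seam is smooth.

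To compare signs, use the same cap data for both problems. They are added in cases (b) and (c), and conjugated in cases (d) and (e). In cases (b)--(d) the caps, the reference operators and the oriented lines $\bigotimes d(\lambda_\sigma)$ then coincide. In case (e) the lines $d(\lambda_\sigma)$ have the same orientations, by Lemma \ref{branes}. In case (a) use one fixed path from $\R^{2n}$ to the diagonal in all caps. Since the diagonal is standard, the spin structures on these paths can be chosen so that the new loop is always this path followed by its reverse, with the trivial spin structure.

In cases (a) and (e), a cap for $F'$ is therefore the cap for $F$ preceded by a fixed operator, which passes from one reference problem to the other. So the new line $o_x$ is the old one tensored with a line independent of $x$. This defines $\iota$. The two orientations of a solution differ by a Koszul sign and by a sign computed from the reference operators and the fixed operators alone. That sign does not depend on the solution. The same argument on $\R\times\Gamma$ shows that $\iota$ commutes with the differentials up to an overall sign.
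\end{proof}

If $G^+$ is obtained from $G$ by replacing a subgraph, then by \eqref{subst} a morphism between the two subgraphs gives a morphism $G\to G^+$. We call it the \emph{whiskered} morphism.

\begin{proposition}\label{moves}
{\rm (Moves on graphs)}
\begin{enumerate}
\item {\rm (Units)} For each standard diagonal $\Delta$ there is a homogeneous class $\eta\in HF(\id_M,\Delta)$ with the following property. Let $G^+$ be obtained by inserting $\Delta$ into an edge of a graph $G$, and let $H$ be proper. Then composition with the whiskered class is a bijection $HF(G^+,H)\to HF(G,H)$. The same holds for a class from the empty graph to the point, and for the addition of an isolated point vertex.
\item {\rm (Products and duals)} Two proper graphs are isomorphic in $H^0\CC(A,B)$ if one is obtained from the other by merging two nonadjacent vertices into their product, by merging a possibly empty set of parallel internal edges into their product, or by reversing an internal edge and dualizing its label.
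\item {\rm (Transposes)} For each brane $L:A\to B$ and either parity of $L^T$, there is a homogeneous class $\eta_L\in HF(\id_A,L\cdot L^T)$ such that
$$HF(X\cdot L,Y)\to HF(X,Y\cdot L^T),\qquad f\mapsto(1_X\cdot\eta_L)(f\cdot1_{L^T})$$
is bijective for all proper graphs $X:A'\to A$ and $Y:A'\to B$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $F$ be the type of whiskering followed by vertical composition. It has inputs $\Gamma(\id_M,\Delta)$ and $\Gamma(G^+,H)$, and output $\Gamma(G,H)$. One of its patches is a quadrilateral, which contains the only corner of the first input and the output corner of the given edge. Cut it between these two corners. The result is the type $F'$ of whiskering and composition with inputs $\Gamma(\Delta,\Delta)$ and $\Gamma(G^+,H)$, and output $\Gamma(G^+,H)$. Put $\eta=\iota^{-1}(1_\Delta)$. Lemma \ref{same} gives $\iota\Phi_F(\eta,f)=\pm\Phi_{F'}(1_\Delta,f)=\pm f$. The case of the point is the same.

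(b) Let $G'$ be obtained from $G$ by the move. The corresponding change in Lemma \ref{same} turns vertical composition for $G,G',H$ into vertical composition for $G',G',H$. So composition with the even class $\iota^{-1}(1_{G'})\in HF(G,G')$ is a bijection $HF(G',H)\to HF(G,H)$ for all proper $H$. By the Yoneda lemma this class is an isomorphism.

(c) Let $F$ be the type of $(a,f)\mapsto(1_X\cdot a)f$. It has inputs $\Gamma(L,L)$ and $\Gamma(X\cdot L,Y)$, and output $\Gamma(X\cdot L,Y)$. Reverse the seam that runs from the first input to the output. The first input becomes $\Gamma(\id_A,L\cdot L^T)$, the output becomes $\Gamma(X,Y\cdot L^T)$, and the type becomes that of the map in the statement. For $\eta_L=\iota(1_L)$ that map is $f\mapsto\pm\iota f$.
\end{proof}

\section{The Weinstein--Fukaya $2$-category}

\subsection{Construction}

Give each $\Delta_M$ the parity for which the class $\eta$ of Proposition \ref{moves}(a) is even, and do the same for the point. Choose cocycles that represent these classes. Let $S(A,B)$ be the set of all their whiskerings that lie in $\CC(A,B)$, composed with arbitrary renumberings. The functors \eqref{subst} preserve these sets in each variable. By Proposition \ref{Oalg} and Lemma \ref{descend} below, the localizations
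$$\Hom(A,B):=\CC(A,B)[S(A,B)^{-1}]$$
form an $\OO$-algebra in $\Cat_\Bbbk$, and the localization functors form a map of algebras.

\begin{lemma}\label{proper}
{\rm (Morphism categories)} The full subcategory of proper graphs in $\CC(A,B)$ maps to $\Hom(A,B)$ by a quasi-equivalence.
\end{lemma}

\begin{proof}
By Proposition \ref{moves}(a), every proper graph is local for $S(A,B)$. So the functor is fully faithful, by (E3) of Section \ref{conventions}. Every graph maps to a proper one by a composite of elements of $S(A,B)$: insert a diagonal in each free edge and add a point. So the functor is essentially surjective.
\end{proof}

Let $\on{Env}(\OO)$ be the symmetric monoidal envelope of $\OO$. Its objects are finite lists of colors. A morphism is a map of index sets, together with an operation of $\OO$ for each entry of the target. This is an ordinary category. There is a tautological category enriched in it, whose objects are the words and whose morphism object from $A$ to $B$ is the color $(A,B)$. Composition, identities, tensor product and symmetry are given by the series, identity, parallel and permutation diagrams. The axioms of a symmetric monoidal enriched category hold strictly, since both sides of each axiom are the same diagram.

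The $\OO$-algebra $\Hom$ is the same thing as a symmetric monoidal functor $\on{Env}(\OO)\to\Cat_\Bbbk$ \cite[Section 2.2.4]{lurie:ha}.

\begin{definition} {\rm (Weinstein--Fukaya $2$-category)}
$\Symp$ is obtained from the tautological category by change of enrichment along this functor.
\end{definition}

By (E1) this is a symmetric monoidal $\infty$-category enriched in $\Cat_\Bbbk$. Every object is equivalent to a word, and the morphism categories are the $\Hom(A,B)$.

\subsection{Proofs of the main results}

We first note that a composite $\Delta\cdot\Delta'$ of two standard diagonals is an equivalence in $\Symp$. Indeed, by Proposition \ref{moves}(a) and Lemma \ref{proper} it is joined to the identity by a homogeneous isomorphism. So its square is joined to the identity by an even one.

\begin{proof}[Proof of Theorem \ref{main}]
(a) Let $A$ be a word, and take the product of the diagonals of its letters. Merging the output ports gives a brane $\delta:A\to|A|$, and merging the input ports gives a brane $\delta':|A|\to A$. By Proposition \ref{moves}(b), $\delta'\cdot\delta$ is isomorphic to a composite of two standard diagonals of $|A|$. Likewise $\delta\cdot\delta'$ is isomorphic to the parallel composite of such composites for the letters of $A$, or to two point vertices if $A$ is empty. So both are equivalences, and $A$ is equivalent to $|A|$. The tensor product is concatenation of words, which proves (a).

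(b) By Lemma \ref{proper} and Proposition \ref{compare}, it suffices to show that each proper graph $M_0\to M_1$ is isomorphic to a chain. Place its vertices on distinct levels so that every edge goes to a higher level. Insert a diagonal wherever an edge or leg crosses a level. Then merge the vertices on each level, and merge the edges between each two consecutive levels. The result is a chain, and by Proposition \ref{moves} it is isomorphic to the given graph. The diagonal is equivalent to the identity by construction. For chains, the types of vertical and series composition are those of the quilts that define the two compositions in \cite{ww:func}.

(c) For proper graphs, the type of parallel composition has inputs $\Gamma_1,\Gamma_2$ and output $\Gamma_1\sqcup\Gamma_2$. Use the product Floer datum on the output, and translation invariant data on the foam. The rigid solutions are the constants, so the operation is an isomorphism of complexes.

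(d) Turn the input port of $\Delta_M$ into an output port to obtain $c:\emptyset\to(M^\vee,M)$. Turn its output port into an input port to obtain $\varepsilon:(M,M^\vee)\to\emptyset$. Consider the composites
$$z_1=(\id_M\otimes c)\cdot(\varepsilon\otimes\id_M),\qquad z_2=(c\otimes\id_{M^\vee})\cdot(\id_{M^\vee}\otimes\varepsilon).$$
Each has two vertices and one internal edge. Reversing this edge gives a composite of two standard diagonals, so $z_1$ and $z_2$ are equivalences. Replace $\varepsilon$ by $(z_1^{-1}\otimes\id)\cdot\varepsilon$. In the homotopy category the new composites satisfy $z_1'=\id$ and $z_2'\cdot z_2=z_2$, so $z_2'=\id$ too. Thus $M^\vee$ is dual to $M$.

For a brane $L:A\to B$, choose the parity of $L^T$ so that $\eta_L$ is even. By Lemma \ref{proper}, the bijection in Proposition \ref{moves}(c) holds in $\Symp$ for all $1$-morphisms $X$ and $Y$. For $X=L^T$ and $Y=\id_B$, the preimage of the identity is a counit that satisfies one triangle identity. Injectivity for $X=\id_A$ and $Y=L$ gives the other. So $L^T$ is adjoint to $L$ on one side. For the other side apply the same argument to $L^T$, whose transpose is $L$, choosing the parity of $L^T$ anew. Every graph is built from branes, identities and permutations by series and parallel composition. Hence every $1$-morphism has both adjoints.

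(e) Given two choices of Floer data, cap data and consistent systems, let $\PP$ have two copies of each color, one for each choice. Extend the two systems to all trees by Proposition \ref{system}, and let $C$ be the resulting strict algebra. The rectification is natural under inclusion of colors. So the strict algebra for each choice maps by a quasi-isomorphism to the restriction of $C$ to the corresponding copy. The identity bijections between the two copies of each closed graph give a strict isomorphism between these two restrictions. The $\OO$-algebras $\CC$ for the two choices are therefore equivalent. By Lemma \ref{proper} and (E3), the localization inverts exactly those morphisms that induce bijections on $HF(\,\cdot\,,H)$ for all proper $H$. The equivalence preserves this class, and so it descends to the localizations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{categorify}]
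The enriched functor is $\Hom(\pt,\,\cdot\,)$, which exists by (E2). It sends $M$ to $\GFuk(M)$ by Theorem \ref{main}(b). On morphism categories it is adjoint to series composition. On cohomology it therefore sends a chain $G$ to the functor $a\mapsto a\cdot1_G$, and a Floer class $b$ to the natural transformation with components $1_X\cdot b$. These are the quilt counts of \cite{ww:func}. Finally, series composition of chains preserves the numbering of vertices along the chain. So it restricts to the categories $\FF(M_0,M_1)$ of Proposition \ref{compare}, and it is strictly associative by the proof of Proposition \ref{Oalg}.
\end{proof}

\section{Geometric composition}\label{composesec}

In this section we prove Theorem \ref{geomcomp}. Write $G=L_{01}\cdot L_{12}$, $K=L_{02}$ and $Z=L_{01}\times_{M_1}L_{12}$. The exact sequence
$$0\to TZ\to TL_{01}\oplus TL_{12}\to TM_1\to0$$
orients $K$. It also turns the sum of the relative spin structures of $L_{01}$ and $L_{12}$ into one for $K$, which we will adjust below.

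Let $P,Q\in\{G,K\}$. For vanishing Hamiltonians, the generators of $\Gamma(P,Q)$ form a clean intersection diffeomorphic to $Z$. For $P=Q=G$ this uses that $Z\to M_0^-\times M_2$ is an injective immersion. Call an end of this kind \emph{free} if its Hamiltonians vanish, its almost complex structure is constant and split, and no condition is imposed on the limit in $Z$. The linearized operator is taken on sections that may grow slowly along a free end.

We use the versions of (A1)--(A3) for clean intersections \cite[Section 7.1]{fooo}, \cite{schm}. In particular, suppose that two foams are joined along free ends, and consider a rigid pair of regular solutions whose limits in $Z$ match transversally. Then for every long neck there is exactly one solution near this pair, and it is regular.

\begin{lemma}\label{constants}
{\rm (Constant solutions)} Consider a foam whose type is that of the identity of $P$, or of vertical composition for $P,Q,P$ with $P\neq Q$. Suppose that all its ends are free, that $\kappa=0$, and that $J$ is constant and split. Then the constant solution at $z\in Z$ is regular, and the kernel of its linearized operator is $T_zZ$.
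\end{lemma}

\begin{proof}
An element of the kernel converges on the ends, and has zero energy by Stokes' theorem. So it is constant, and lies in $T_zZ$.

Pair the image of $\overline\partial$ with $(0,1)$-forms by means of $\omega$. An element of the cokernel is then a closed $(0,1)$-form $\alpha$ that decays exponentially, and whose tangential component along each seam $\sigma$ lies in the seam condition $\Lambda_\sigma$. Each patch is a disk, so $\alpha=df$, where $f$ converges at each corner and is constant modulo $\Lambda_\sigma$ along $\sigma$. We claim that constants can be added to $f$ on the patches so that it takes values in $\Lambda_\sigma$ on every seam. Then $\alpha=\overline\partial f$ lies in the image, and so $\alpha=0$.

For the identity types, make $f$ vanish at the roots. For the two compositions, make $f$ vanish at the corners of the first input, which lie in three different patches. This settles the three seams that meet the first input. For $K,G,K$ the limit of $f$ at the second input then lies in $T_zZ$. It projects into $TK$, which settles the remaining seam. For $G,K,G$ the limit of the $M_0$ and $M_2$ components at the second input lies in $TK$, and so lifts to $T_zZ$. Choose the constant on the second $M_1$ patch so that the limit is this lift. This settles the two remaining seams.
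\end{proof}

\begin{proof}[Proof of Theorem \ref{geomcomp}]
\emph{Orientations.} Shift the asymptotic operator at $z\in Z$ by $-\epsilon$. This makes it nondegenerate. It allows slow growth at an input and requires decay at the output. Section \ref{orientsec} then defines a line $o_z$. Proposition \ref{orient}, applied on $\R\times\Gamma(P,Q)$, identifies the lines for different cap data. So the lines form a local system $o^{PQ}$ on $Z$. With decay at the output, the operators in Lemma \ref{constants} are invertible. Hence $o^{PP}$ and $o^{GK}\otimes o^{KG}$ are trivial and even. By (O2), twisting the relative spin structure of $K$ by a double cover twists $o^{GK}$ by that cover. We can therefore choose the relative spin structure and parity of $K$ so that all four local systems are trivial and even. Fix trivializations. By the hypothesis on disk invariants, $K$ is now a brane.

\emph{The classes.} Consider a foam whose inputs are free and whose output has a regular Floer datum, with generic $\kappa$. The relation \eqref{energyindex} still holds when the limits vary in $Z$, since $Z$ is connected. By Proposition \ref{orient} the parity of the index is determined by the limit at the output. So if a nonconstant trajectory breaks off at a free end, the remaining configuration has less energy, and its index is smaller by at least two. Such breaking is thus excluded in dimensions zero and one, in the same way as bubbling. The count of rigid solutions is therefore a cocycle. Its class depends only on the type, and is compatible with gluing along regular ends. Let $\phi_{PQ}\in HF^0(P,Q)$ be the class for the type $1_{\Gamma(P,Q)}$ with a free input.

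\emph{Their products.} Let $S$ be a regular foam that computes $\phi_{PP}$, and let $S'$ be one of the foams in Lemma \ref{constants}. Glue $S'$ to the input of $S$, and let the length of the neck tend to infinity. Gluing in a constant solution on $S'$ changes neither energy nor index. So, by the same index argument, solutions of index zero can converge only to a rigid solution on $S$ together with a constant on $S'$. For long necks there are no solutions of negative index. Conversely, by Lemma \ref{constants} and gluing, each rigid solution on $S$ gives exactly one solution for a long neck, and it is regular. The signs agree up to one overall sign, because $Z$ is connected. A small generic perturbation does not change this count. So the class of the glued foam is $\pm\phi_{PP}$.

If $S'$ has the identity type, the glued foam computes $1_P$. If $S'$ has the type of vertical composition, the glued foam computes $\phi_{PQ}\phi_{QP}$. Hence $\phi_{GK}\phi_{KG}=\pm1_G$ and $\phi_{KG}\phi_{GK}=\pm1_K$. So $G$ and $K$ are isomorphic in $\Hom(M_0,M_2)$, and the last claim follows from Theorem \ref{categorify}.
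\end{proof}

\section{Conventions on enriched $\infty$-categories}\label{conventions}

We use the enriched $\infty$-categories of Gepner and Haugseng \cite{gh}. Let $D(\Bbbk)$ be the derived $\infty$-category of $\Z_2$-graded complexes over $\Bbbk$. Since $\Bbbk$ is a principal ideal domain, the functor from complexes of free modules to $D(\Bbbk)$ is symmetric monoidal. We rely on the following known results.

\begin{enumerate}
\item[(E1)] {\rm (Change of enrichment)} For a symmetric monoidal $\infty$-category $\UU$, the $\UU$-enriched $\infty$-categories form a symmetric monoidal $\infty$-category $\Cat^\UU$. A \emph{symmetric monoidal} enriched $\infty$-category is a commutative algebra in it. A symmetric monoidal functor $\UU\to\UU'$ induces a symmetric monoidal functor $\Cat^\UU\to\Cat^{\UU'}$, which applies the given functor to morphism objects. If $\UU$ is presentably symmetric monoidal, so is $\Cat^\UU$. If $\UU$ is an ordinary category, then $\Cat^\UU$ is the $(2,1)$-category of ordinary enriched categories \cite[Sections 5--6]{gh}. We put $\Cat_\Bbbk=\Cat^{D(\Bbbk)}$. It is the localization of dg categories at the quasi-equivalences \cite{haug}.
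\item[(E2)] {\rm (Yoneda)} A presentably symmetric monoidal $\UU$ is enriched in itself \cite[Section 7]{gh}. Each object of a $\UU$-enriched $\infty$-category corepresents an enriched functor to $\UU$ \cite{hinich}.
\item[(E3)] {\rm (Localization)} Let $S$ be a set of closed even morphisms in a dg category $\CC$. There is an essentially surjective functor $\pi:\CC\to\CC[S^{-1}]$ such that, for every $\mathcal E$, restriction along $\pi$ identifies $\on{Map}(\CC[S^{-1}],\mathcal E)$ with the components of $\on{Map}(\CC,\mathcal E)$ that invert $S$ \cite[Section 8.2]{toen}. An object $H$ is \emph{local} if $\hom(\,\cdot\,,H)$ takes $S$ to quasi-isomorphisms. In that case $\pi$ is a quasi-isomorphism on $\hom(G,H)$ for all $G$ \cite{drin}, \cite[Section 3.1]{gps}. A morphism in an internal Hom of $\Cat_\Bbbk$ is invertible if and only if it is invertible on each object \cite{toen}. See \cite{dyck} for the $\Z_2$-graded setting.
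\end{enumerate}

\begin{lemma}\label{descend}
{\rm (Localization of algebras)} Let $(\CC_c)$ be an algebra over a colored operad $\OO$ in $\Cat_\Bbbk$, with a set $S_c$ of morphisms for each color $c$. Suppose that every operation takes an element of these sets in one variable, and identities in the others, to an element of these sets. Then the $\CC_c[S_c^{-1}]$ form an $\OO$-algebra, in an essentially unique way, such that the functors $\pi_c$ form a map of algebras.
\end{lemma}

\begin{proof}
Apply (E3) to internal Homs, one variable at a time. This shows that restriction along $\bigotimes_i\pi_{c_i}$ identifies the maps out of $\bigotimes_i\CC_{c_i}[S_{c_i}^{-1}]$ with those maps out of $\bigotimes_i\CC_{c_i}$ that invert the given morphisms in each variable.

Give the arrow category $\on{Fun}(\Delta^1,\Cat_\Bbbk)$ the pointwise tensor product. Pull back its source functor along the algebra $\OO\to\Cat_\Bbbk$. Let $\OO'$ be the full suboperad of the pullback on the colors $(c,\pi_c)$. The fiber of $\OO'\to\OO$ over an operation $D$ is the space of factorizations of $\pi_c\circ D$ through $\bigotimes_i\pi_{c_i}$. By the first paragraph and the hypothesis, this space is contractible. So $\OO'\to\OO$ is an equivalence, and the target functor $\OO'\to\Cat_\Bbbk$ is the required algebra.
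\end{proof}

\end{document}
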